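# Degenerate embedded constant mean curvature surfaces and singularities of their moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct properly embedded constant mean curvature surfaces of finite topology in $\mathbb R^3$ that have Delaunay ends and carry a nonzero square-integrable Jacobi field. They are singular points of the Kusner–Mazzeo–Pollack moduli space, which in general is not even a topological manifold. We also show that an embedded surface is not determined by its genus and its asymptotic Delaunay surfaces. Degenerate Alexandrov-embedded examples exist with any number $k\ge3$ of ends.

## 1. Introduction

CMC means mean curvature $1$, that of the unit sphere. Let $\mathcal M_{g,k}$ be the space of complete Alexandrov-embedded CMC surfaces of genus $g$ with $k$ labelled ends. We do not divide by rigid motions. Each end is asymptotic to a Delaunay unduloid [KKS].

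Many embedded examples are known. They come from gluing [Kap, BK], and from the DPW method by Traizet's construction [Tr] together with Raujouan's uniform control of Delaunay ends [Rau].

A surface is *nondegenerate* if its Jacobi operator $\mathcal L=\Delta+|A|^2$ has no $L^2$ kernel. Kusner, Mazzeo and Pollack [KMP] proved that $\mathcal M_{g,k}$ is locally a real analytic variety. Near a nondegenerate surface it is a $3k$-dimensional manifold, and surfaces are locally determined by their asymptotic unduloids.

Nondegeneracy is known for the glued surfaces of [MP, MPP] and for genus zero with three ends [KKR]. The strongest general result, due to Große-Brauckmann, Korevaar, Kusner, Ratzkin and Sullivan [GKKRS], covers all genus zero surfaces with coplanar ends. They note that no degenerate Alexandrov-embedded surface other than the sphere is known, and they suggest that their methods might extend to coplanar surfaces of higher genus. They raise two questions, which to my knowledge have remained open:

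* Is every surface in $\mathcal M_{g,k}$, $k\geq 3$, nondegenerate?
* Do the asymptotic unduloids determine the surface?

Both answers are negative.

**Theorem 1.** *For every $k\ge3$ there are infinitely many noncongruent surfaces $M\in\mathcal M_{2k+1,k}$, with coplanar ends and the symmetries of a regular $k$-gonal prism, that have the following properties.*

*(a) $M$ has a nonzero $L^2$ Jacobi field.*

*(b) $M=M_0$ lies on a smooth curve $M_\tau\in\mathcal M_{2k+1,k}$ such that, for $\tau\neq0$, the surfaces $M_\tau$ and $M_{-\tau}$ are distinct and have the same asymptotic unduloids.*

*(c) In the chart of [KMP] at $M$, the moduli space is not a $C^1$ submanifold. If $k$ is a prime power, no neighbourhood of $M$ in $\mathcal M_{2k+1,k}$ is a topological manifold.*

*There is a $k_0$ such that for $k\ge k_0$ all these surfaces can be taken properly embedded.*

**Theorem 2.** *For every $k\ge k_0$ there are two noncongruent properly embedded CMC surfaces of genus $2k+1$ with the same $k$ asymptotic unduloids.*

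We do not compute $k_0$. For $k<k_0$ we prove only Alexandrov embeddedness.

**Method.** The map from triunduloids (genus zero, three ends) to their forces has a fold. We glue $5k$ triunduloids end to end along a planar graph with dihedral symmetry, with one free orbit of vertices at the fold. Among cyclically symmetric surfaces, the problem reduces to a small antisymmetric perturbation of the equation $x^2=y^2$. Its two branches must still cross. Torque balancing forces the ends to stay fixed to first order along the symmetry-breaking branch.

End-to-end gluing is due to Ratzkin [Rat]; see also [JP]. Our use of overlapping cutoffs is borrowed from gauge theory. For embeddedness we need a triunduloid with two nearly cylindrical ends, so small-neck results do not suffice. Section 6 instead develops the maximum principle for conjugate cousins of [GKS1] into a barrier argument.

## 2. Background

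Write $\mathbb R^3=\mathbb C\times\mathbb R$. *Even* means invariant under reflection in the horizontal plane $\mathbb C$.

An unduloid with necksize (neck circumference) $n\in(0,\pi)$ has eccentricity $e=1-n/\pi$ and normalized weight $f=1-e^2$. Its necksize and period are
$$n(f)=\pi\big(1-\sqrt{1-f}\big),\qquad P(f)=2\int_0^{\pi/2}\sqrt{\cos^2u+f\sin^2u}\,du .$$
Put $Q=P'/P$. It is positive and continuous on $(0,1]$, and $Q(f)\sim\frac14\log(1/f)$ as $f\to0$.

The *force* $F$ of an end is $f$ times its unit direction. For $F\in\mathbb C$, the period vector is $\Lambda(F)=P(|F|)F/|F|$. The derivative $D\Lambda$ is symmetric with positive eigenvalues $P'$ and $P/f$.

We use the following published results.

**(A)** [KKS]. Ends converge exponentially, with all derivatives, to unduloids. If $c_j$ lies on the $j$th axis, then $\sum F_j=0$ and $\sum c_j\times F_j=0$. If all axes lie in $\mathbb C$, the surface is even, and its outward normal $N$ satisfies $N_3>0$ on the open upper half.

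**(B)** [GKS1, GKS2, GKKRS]. Triunduloids have coplanar ends and are nondegenerate. Their space modulo rigid motions is diffeomorphic to the space of triples $(p_1,p_2,p_3)$ of distinct points of $S^2$ modulo $SO(3)$. The necksizes are the three spherical distances. By uniqueness, two ends of equal necksize are exchanged by a mirror symmetry.

**(C)** [KMP]; for the equivariant version see [GKS2, §5]. For $M\in\mathcal M_{g,k}$, let $\mathcal J$ be the space of Jacobi fields of subexponential growth. Let $\mathcal J_0$ be the subspace of $L^2$ fields; these decay exponentially. Let $W$ be the $6k$-dimensional space of cut-off variations of the asymptotic unduloids. Let $H^j_\delta$ be the Sobolev space of functions decaying at a small exponential rate $\delta$.

1. If $M$ is nondegenerate, $\mathcal L:H^6_\delta\oplus W\to H^4_\delta$ is onto with kernel $\mathcal J$. The implicit function theorem then gives the smooth structure of $\mathcal M_{g,k}$.
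2. The image of $\mathcal J/\mathcal J_0$ in $W$ is Lagrangian for the symplectic form given by Green's formula.
3. A neighbourhood of $M$ in $\mathcal M_{g,k}$ is the zero set of an analytic map from a ball in $\mathcal J$ to $\mathcal J_0$. The directions of the ends are analytic in this chart. The chart can be chosen equivariant for a finite symmetry group $G$. The $G$-invariant surfaces are then the zeros of a map from a ball in $\mathcal J^G$ to $\mathcal J_0^G$.

Consider pairwise nonparallel forces $F_1,F_2,F_3\in\mathbb C$ with sum zero and $0<|F_i|<1$. Put $n_i=n(|F_i|)$ and consider the four numbers
$$n_1+n_2-n_3,\quad n_2+n_3-n_1,\quad n_3+n_1-n_2,\quad 2\pi-n_1-n_2-n_3 .$$
Call the triple *regular* if all four are positive. Call it *critical* if one of them vanishes, and denote that function of the forces by $g$. The other three are then positive. By (B), every regular or critical triple is realized by an even triunduloid.

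**Lemma 3.** *Let $\mathcal T$ be the space of even triunduloids near a given one, modulo horizontal translations. At a regular triple, the forces are local coordinates on $\mathcal T$. At a critical triple, there is a function $x$ such that $(F,x)$ identifies $\mathcal T$ with the manifold $\{x^2=g(F)\}$.*

*Proof.* A balanced nonparallel triple of forces is locally equivalent to its three necksizes and a rotation angle. Put $x_0=\det(p_1,p_2,p_3)$ and $s=\frac12\sum n_i$. The Gram determinant gives
$$x_0^2=4\sin s\,\sin(s-n_1)\sin(s-n_2)\sin(s-n_3).$$
Where $x_0\ne0$, the three distances are coordinates on spherical triples. Where $x_0=0$, two distances and $x_0$ are coordinates. Near such a point the right side is $g$ times a positive function, so we rescale $x_0$ to obtain $x$. Now apply (B). ∎

The next result is proved in Section 6, independently of Sections 3–5.

**Proposition 4.** *Consider a sequence of necksize triples $(n,n,n')$ of one of these types:*

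*(S) $n\to0$, and the angles of the convex spherical triangle with these sides converge to limits in $(0,2\pi/3)$;*

*(F) $2n+n'=2\pi$ and $n'\to0$.*

*Then all but finitely many of these triples are realized by embedded triunduloids.*

## 3. A balanced planar graph

Put $\theta=\pi/k$ and $\omega=e^{i\theta}$. Let $C_k$ be the group generated by multiplication by $\omega^2$. Let $\sigma$ be complex conjugation, and let $D_k=\langle C_k,\sigma\rangle$.

For $0<\alpha<\rho$ and $0<\beta<\rho\cos\theta$, set
$$\begin{gathered}F_1=i\alpha\omega,\qquad F_2=-i\beta,\qquad F_3=-i(\alpha\omega-\beta),\\ F_4=i(\rho-\alpha)\omega,\qquad F_5=-i(\rho\omega-\beta),\qquad F_0=2\rho\sin\theta .\end{gathered}\tag{1}$$
Assume that all $f_j=|F_j|$ are less than $1$.

Choose $v_1$ in the wedge $0<\arg z<\theta$. Put $v_2=v_1+\eta F_3$ with $\eta>0$ small. Let $v_3$ be the point where $v_2+\mathbb R_+F_5$ meets $\mathbb R$. Draw

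* the segments $v_1v_2$ and $v_2v_3$;
* the segments joining $v_1$ to its mirror images in $\mathbb R\omega$ and in $\mathbb R$;
* the segment joining $v_2$ to its mirror image in $\mathbb R\omega$;
* the ray $v_3+\mathbb R_+$.

Let $\Gamma$ be the $D_k$-orbit of this figure.

Both $\operatorname{Re}z$ and $\operatorname{Re}(z\bar\omega)$ increase strictly along $v_1v_2v_3$. Along each perpendicular from $v_1$ or $v_2$ to a wall, one of these functions is constant and the other decreases. Hence $\Gamma$ is embedded. It is connected and trivalent, with $5k$ vertices, $7k$ edges and $k$ rays. Its first Betti number is $2k+1$.

Assign to $v_1,v_2,v_3$ the force triples
$$(F_1,F_2,F_3),\qquad(-F_3,F_4,F_5),\qquad(-F_5,-\bar F_5,F_0),$$
and extend by symmetry. Each triple sums to zero. Each half-edge $h$ carries a force $F_h$ pointing along it. Write $z_v$ for the position of the vertex $v$. For an edge from $v$ to $v'$ with halves $h,h'$, there is a number $q_h=q_{h'}>0$ with
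$$F_h+F_{h'}=0,\qquad z_{v'}-z_v-\tfrac12q_h\big(\Lambda(F_h)-\Lambda(F_{h'})\big)=0.\tag{2}$$

Now fix the $q_h$ and vary the positions and forces. Let $\mathcal X$ be the space of $C_k$-equivariant assignments of a position and a balanced triple to each vertex, subject to the ray force $F_0$ at $v_3$ being real. It has dimension $5\cdot6-1=29$. The left sides of (2) define a $\sigma$-equivariant map $\Psi$ from a neighbourhood of $\Gamma$ in $\mathcal X$ to $\mathbb R^{28}$.

**Lemma 5.** *The map $(\Psi,F_0)$ is a local diffeomorphism. The curve $\Psi=0$ consists of $D_k$-symmetric graphs with forces of the form (1), and is parametrized by $\rho$.*

*Proof.* Consider a variation with $\dot\Psi=0$ and $\dot F_0=0$. By balancing at the vertices,
$$\sum_{\rm edges}q_h\langle\dot F_h,D\Lambda\,\dot F_h\rangle=\sum_{\rm edges}\langle\dot F_h,\dot z_{v'}-\dot z_v\rangle=-\sum_v\Big\langle\sum_{h\text{ at }v}\dot F_h,\dot z_v\Big\rangle=0 .$$
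So all $\dot F_h$ vanish. Then $\dot z_v$ is independent of $v$, and equivariance makes it zero. This proves the first statement. Local uniqueness implies that the solutions are $\sigma$-invariant. Symmetry and balancing then give (1). ∎

**Lemma 6.** *For every $k\ge3$, the graph can be chosen so that:*

*(i) one of $v_1,v_2$, called $v_+$, has a critical triple, and the other two of $v_1,v_2,v_3$ have regular triples;*

*(ii) the function $g$ at $v_+$ satisfies $dg/d\rho\ne0$ along $\Psi=0$.*

*For all large $k$ we can also arrange that:*

*(iii) the three triples are realized by embedded triunduloids;*

*(iv) $z_{v_3}/P(f_0)$ has nonzero derivative along $\Psi=0$.*

*Proof.* Write $q_j$ for the coefficient of the edge with force $F_j$. Computing the distances from $v_2$ to the two walls shows that along the curve
$$q_4P(f_4)=q_1P(\alpha)+2q_3P(f_3)\frac{\alpha-\beta\cos\theta}{f_3},$$
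$$2q_5\operatorname{Re}\Lambda(\rho\omega-\beta)=q_2P(\beta)+2q_3P(f_3)\frac{\beta-\alpha\cos\theta}{f_3}.$$
As $\eta\to0$, we have $q_3\to0$, and the other $q_j$ have positive limits. Put $\Xi=\log\operatorname{Re}\Lambda(\rho\omega-\beta)$. At $q_3=0$, differentiation in $\rho$ gives
$$\alpha'=\frac{Q(f_4)}{Q(\alpha)+Q(f_4)},\qquad \beta'=\frac{\Xi_\rho}{Q(\beta)-\Xi_\beta}.\tag{3}$$
Positivity of $D\Lambda$ gives $\Xi_\beta<0$. With $\mu=\arg(\rho\omega-\beta)\in(\theta,\pi/2)$, the number $\Xi_\rho$ has the sign of
$$P'(f_5)\cos\mu\cos(\mu-\theta)+\frac{P(f_5)}{f_5}\sin\mu\sin(\mu-\theta)>0 .$$
So the linear system for $(\alpha',\beta')$ is invertible at $q_3=0$, and $\alpha',\beta'>0$ there. It suffices to check (ii) and (iv) using (3), and then take $\eta$ small.

*Large $k$.* Define $e$ by $2e/(1+e)=\sin(\theta/2)$, and take $\alpha=\beta=1-e^2$. Then $f_3=4e(1-e)$. The necksizes at $v_1$ are $\pi(1-e),\ \pi(1-e),\ 2\pi e$. This triple is critical and of type (F), with
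$$g=2\pi-n(\alpha)-n(\beta)-n(f_3).$$
Here $g_\alpha=g_\beta<0$ and $g_\rho=0$, so (ii) holds.

Take $\rho=\alpha+f_3$. The force triangles at $v_2$ and $v_3$ are isosceles, with apex angles $\pi/2+\theta/2$ and $\pi/2+3\theta/2$, and with sides $O(\theta)$. Since $n(f)=\pi f/2+O(f^2)$, these triples are regular and of type (S). Proposition 4 gives (iii).

For (iv), at $q_3=0$ we have
$$2z_{v_3}=q_1P(\alpha)/\sin\theta+q_2P(\beta)(\cot\theta+\tan\mu).$$
Choosing $v_1$ close to the real axis makes $q_2/q_1$ small, and hence makes $(\log z_{v_3})'$ as close to $Q(\alpha)\alpha'$ as we wish. As $k\to\infty$, we have $Q(\alpha)\alpha'\to Q(1)>0$, whereas $(\log P(f_0))'=2\sin\theta\,Q(f_0)\to0$. This proves (iv).

*Any $k\ge3$.* Fix $\rho$ so small that the weights $(\rho,\rho,2\rho\sin\theta)$ are regular and $n'(\rho)<2n'(0)$. At $v_2$ consider
$$g=n(f_3)+n(f_4)-n(f_5).$$
As $\varepsilon\to0$, the function $\varepsilon^{-1}g(\varepsilon a,\varepsilon b,\rho)$ converges in $C^1_{\rm loc}$, for $a>0$, to
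$$g^0(a,b)=n'(0)\,|a\omega-b|-n'(\rho)(a-b\cos\theta).$$
We have $g^0(1,0)<0<g^0(1,1)$, and $g^0$ is convex in $b$. So there is a zero $(1,b_0)$ with $0<b_0<1$ and $g^0_b>0$. By homogeneity, at this zero
$$g^0_a+g^0_b=(1-b_0)g^0_b>0 .$$
Thus $g$ vanishes at $\alpha=\varepsilon$, $\beta=(b_0+o(1))\varepsilon$. For small $\varepsilon$, the triples at $v_1$ and $v_3$ are regular.

As $\varepsilon\to0$, we have $\Xi_\rho\to Q(\rho)$, and $\Xi_\beta$ stays bounded. By (3), both $\alpha'$ and $\beta'$ are asymptotic to $Q(\rho)/Q(\varepsilon)$. Also $g_\rho=O(\varepsilon)$. Therefore
$$Q(\varepsilon)\,\frac{dg}{d\rho}\longrightarrow Q(\rho)(g^0_a+g^0_b)>0 .\qquad∎$$

## 4. Gluing

Fix $\Gamma$ as in Lemma 6. Choose even triunduloids $\Sigma_v$ with the given forces, embedded if $k$ is large. Make this choice and all those below $D_k$-equivariantly. This is possible at $v_3$ by the mirror symmetry in (B).

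### 4.1 The building blocks

For $F,c\in\mathbb C$, consider the unduloid with force $F$ and a neck centred at $c$. Parametrize it by $Y_{F,c}(t,\vartheta)$. Here $t$ is proportional to meridian arclength, the necks lie at integer $t$, the marked neck is $t=0$, and $\vartheta$ is measured upwards from the direction $iF$. For an integer $L$,
$$Y_{-F,\,c+L\Lambda(F)}(L-t,\pi-\vartheta)=Y_{F,c}(t,\vartheta).\tag{4}$$
Let $\mathcal N_f(u)$ be the mean curvature, minus $1$, of the normal graph of $u$. It is a smooth function of $f=|F|$, of $t$, and of the 2-jet of $u$. It is 1-periodic in $t$ and satisfies $\mathcal N_f(0)=0$.

Mark a distant neck on each end $h$ of $\Sigma_v$, and translate $\Sigma_v$ so that the three neck centres sum to zero. For $t\ge0$, the end is the graph of a small function $u^0_h$. Choose $\delta$ below the decay rates of these functions.

For nearby data $a=(F_h,c_h)_{h\text{ at }v}$ with $\sum c_h=0$, choose a smooth family of even immersions $Z_a$ deforming $\Sigma_v$, and transverse fields $\nu_a$. We require that for $t\ge1$, $Z_a$ is the graph of $u_h^0$ over $Y_{F_h,c_h}$ and $\nu_a$ is the normal of that unduloid. The forces need not balance at this stage.

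For small even $w\in H^6_\delta$, put
$$X_{a,w}=Z_a+w\nu_a,\qquad \mathcal H_v(a,w)=H(X_{a,w})-1\in H^4_\delta .$$
On the end $h$, this equals $\mathcal N_{|F_h|}(u_h)$ with $u_h=u_h^0+w$. The map $\mathcal H_v$ is smooth. By (B) and (C1) it is a submersion onto even functions, since the condition $\sum c_h=0$ only removes translations from the kernel. Its zero set is the manifold $\mathcal T_v$ of Lemma 3.

### 4.2 The equations

Let $m$ be a large integer and put $L_h=\lfloor mq_h\rfloor$. Translate the block at $v$ by $mz_v$, where $z_v$ is now a variable. For each edge impose the *matching conditions*
$$F_h+F_{h'}=0,\qquad z_{v'}-z_v+\frac{c_{h'}-c_h}{m}-\frac{L_h}{2m}\big(\Lambda(F_h)-\Lambda(F_{h'})\big)=0.\tag{5}$$
By (4), they say that the two translated unduloids coincide.

Fix $h$, and write $L=L_h$, $u=u_h$ and $u'(t,\vartheta)=u_{h'}(L-t,\pi-\vartheta)$. Choose cutoffs, with derivatives bounded independently of $L$, such that:

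* $\chi=1$ for $t\le3L/4$ and $\chi=0$ for $t\ge3L/4+1$;
* $\zeta=1$ for $t\le L/2-1$, and $\zeta(t)+\zeta(L-t)=1$.

Put $\tilde\chi(t)=\chi(L-t)$. When (5) holds, join the two blocks by the normal graph of $\chi u+\tilde\chi u'$ over $1\le t\le L-1$.

Whether or not (5) holds, define
$$E_h=\zeta\cdot\big[\mathcal N(\chi u+\tilde\chi u')-\chi\mathcal N(u)-\tilde\chi\mathcal N(u')\big],\qquad \mathcal N=\mathcal N_{|F_h|}.$$
It is supported in $L/4-1\le t\le L/2+1$, where $\chi=1$. Put $\mathcal E_v=\mathcal H_v+\sum E_h$, summing over the glued ends at $v$. The mean curvature of the glued surface is then exactly
$$H-1=\sum_v\chi_v\,\mathcal E_v,\tag{6}$$
where $\chi_v$ equals $\chi$ on the glued ends of $\Sigma_v$ and $1$ on the rest of $\Sigma_v$.

For $t\le L/4$, the bracket vanishes when the jet of $u'$ vanishes. So it carries a factor $e^{-3\delta L/4}$, against the weight $e^{\delta L/4}$. For $L/4\le t\le L/2+1$, it vanishes when either jet vanishes. So it carries a factor $e^{-\delta L}$, against the weight $e^{\delta t}$. These factorizations persist under differentiation in the parameters. Hence $E_h$, as a map into $H^4_\delta$, is $O(e^{-\delta L/2})$ in every $C^j$ norm, on a neighbourhood independent of $m$.

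We solve (5) together with $\mathcal E_v=0$, for $C_k$-equivariant data with $F_0$ real. The system is $\sigma$-equivariant.

By (6), a solution gives a CMC surface of genus $2k+1$ with $k$ ends. It is invariant under the group $G$ generated by $C_k$ and the horizontal reflection. It is Alexandrov embedded: cut the immersed solids bounded by the blocks along discs, insert solid tubes, and perturb.

Suppose the blocks are embedded. Choose a fixed large radius outside which, for each block, the solid half-cylinders of radius $2$ about its three ends are disjoint for all nearby data. Inside the corresponding balls, the glued surface is $C^1$-close to embedded compact pieces. Outside them it consists of embedded tubes. These are disjoint, because after scaling by $1/m$ they follow a small deformation of the embedded graph $\Gamma$, whose rays have distinct directions. So for large $m$, all solutions in a fixed small neighbourhood are properly embedded.

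### 4.3 Reduction to one equation

By the implicit function theorem, the solutions of $\mathcal E_v=0$ form a manifold that converges smoothly to the $C_k$-equivariant part of $\prod\mathcal T_v$. Identify these manifolds by projecting along a $\sigma$-invariant complement of the tangent space.

There are two critical $C_k$-orbits of vertices, those of $v_+$ and $v_-=\sigma v_+$. Let $x,g_+$ be the functions of Lemma 3 at $v_+$, and let $y,g_-$ be their transports by $\sigma$. With the positions included, the remaining unknowns range over the manifold
$$\mathcal P=\{x^2=g_+,\ y^2=g_-\}\subset\mathcal X\times\mathbb R^2 .$$
On $\mathcal P$, the conditions (5) read $\Psi+R_m=0$, where $R_m\to0$ in every $C^j$ norm. Extend $R_m$ off $\mathcal P$ by a fixed equivariant retraction. We must solve
$$\Psi+R_m=0,\qquad g_++g_-=x^2+y^2,\qquad x^2-y^2-(g_+-g_-)=0 .$$

By Lemma 5 and Lemma 6(ii), $(\Psi,g_++g_-)$ are local coordinates on $\mathcal X$. So the first two equations determine a point of $\mathcal X$ as a smooth function of $(x,y)$ in a fixed disc. Let $\Phi_m(x,y)$ be the left side of the third equation after this substitution. Since $g_+=g_-$ on $\Psi=0$, and by equivariance,
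$$\Phi_m\to x^2-y^2\ \text{ in }C^3,\qquad \Phi_m(y,x)=-\Phi_m(x,y).$$
Thus $\Phi_m=(x-y)\tilde\Phi_m$, where $\tilde\Phi_m$ is symmetric and tends to $x+y$ in $C^2$.

For large $m$, the zero set of $\Phi_m$ therefore consists of two smooth curves. They cross transversally at one point, which tends to the origin, and $d\Phi_m\neq0$ at their other points. One curve is the diagonal and consists of $D_k$-symmetric surfaces. The other is parametrized by $\tau=(x-y)/2$ and gives surfaces with
$$M_{-\tau}=\sigma M_\tau .$$
Put $M=M_0$.

## 5. Proofs of Theorems 1 and 2

**Lemma 7.** *For large $m$, the normal velocities of the two curves at $M$ are linearly independent Jacobi fields.*

*Proof.* One is invariant under $\sigma$ and the other changes sign. So it suffices to show that both are nonzero.

Normalize the tangent vector to $(\dot x,\dot y)=(1,\pm1)$. On a fixed compact piece of $\Sigma_{v_+}$, the immersion is $mz_{v_+}+X_{a,w}$. Its normal velocity is the sum of a horizontal translation field and the normal velocity $J_m$ of $X_{a,w}$. As $m\to\infty$, $J_m$ converges to the Jacobi field $J$ representing $\partial_x\in T\mathcal T_{v_+}$.

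If the velocity vanished for infinitely many $m$, then $J$ would be a translation field on that piece. By unique continuation it would be one on all of $\Sigma_{v_+}$. This contradicts $\partial_x\neq0$. ∎

**Proof of (a) and (b).** Consider the end of $M_\tau$ at $v_3$. Its force $F_0(\tau)$ is real. Let $c(\tau)\in\mathbb C$ be the centre of its marked neck. By $C_k$ symmetry, all $k$ ends have the same torque about the vertical axis. By (A) this torque vanishes, so $c(\tau)$ is real.

Since $M_{-\tau}=\sigma M_\tau$, both $F_0$ and $c$ are even functions of $\tau$. Hence $M_\tau$ and $M_{-\tau}$ have the same asymptotic unduloids. By Lemma 7 they are distinct for small $\tau\neq0$. This proves (b).

Moreover, $\dot F_0=\dot c=0$ at $\tau=0$. So on every end the velocity comes only from $\dot w\in H^6_\delta$. It is an $L^2$ Jacobi field, and it is nonzero by Lemma 7. This proves (a).

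The asymptotic axes have only the origin in common, and the distance from $M$ to the origin tends to infinity with $m$. So we obtain infinitely many congruence classes. Embeddedness for large $k$ follows from Lemma 6(iii) and Section 4.2. ∎

**Lemma 8.** *At $M$ we have $\dim\mathcal J_0^G=1$. At the other points of the two curves, $\mathcal J_0^G=0$.*

*Proof.* The conditions (5) cut out a submanifold of the parameter space, since the $F_h$ and the points $mz_v+c_h$ are independent variables. By Section 4.3, the linearization of the full system has the same corank as $d\Phi_m$. So the linearization of $(\mathcal E_v)$ on this submanifold has corank at most $1$ at $M$, and is onto at the other points.

A tangent vector to the submanifold gives a variation of the glued surface. Its normal velocity $J$ has at most linear growth. By (6), $\mathcal LJ$ is a fixed nonzero multiple of $\sum\chi_v\dot{\mathcal E}_v$. If $\phi\in\mathcal J_0^G$, Green's formula gives $\int\phi\,\mathcal LJ=0$. Thus the functional
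$$(\psi_v)\longmapsto\int\phi\sum_v\chi_v\psi_v$$
annihilates the range of the linearization. It is nonzero if $\phi\neq0$, because every compactly supported smooth $G$-invariant function has the form $\sum\chi_v\psi_v$. So $\dim\mathcal J_0^G$ is at most the corank. Part (a) gives equality at $M$. ∎

**Proof of (c).** The space $W^G$ has dimension $4$. By (C2), $\dim\mathcal J^G=2+\dim\mathcal J_0^G$.

Let $\mathcal S$ be the set of $G$-invariant surfaces near $M$ whose first end points along $\mathbb R_+$. This is a slice for rotation about the vertical axis. By (C3) and Lemma 8, $\mathcal S$ is the zero set of one analytic function on a 2-dimensional disc. It contains two curves with independent tangents. Near their other points it is a 1-manifold, again by (C3) and Lemma 8. So it is not the whole disc.

A proper analytic subset of a disc is locally a finite union of arcs issuing from a point. Thus $\mathcal S$ is a cone over $r\ge4$ points. The set of $G$-invariant surfaces is locally $\mathbb R\times\mathcal S$, which is not a manifold. But the fixed set of a finite group acting linearly on an invariant $C^1$ submanifold is a manifold. This proves the first assertion.

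Now consider any nearby $C_k$-invariant surface. Its forces have equal vertical components, which vanish by (A). Its axes therefore lie in one horizontal plane, which by (A) is a mirror plane. So the fixed set of $C_k$, acting by rotation and relabelling, is locally $\mathbb R^2\times\mathcal S$. Its third local homology group at $M$ has rank $r-1\ge3$ over every field.

By Smith's theorem [Bo, Ch. V], the fixed set of a finite $p$-group acting on a topological manifold is a $\mathbb Z/p$-homology manifold. So if $k$ is a power of $p$, the moduli space is not a topological manifold near $M$. ∎

**Proof of Theorem 2.** In the limit $m\to\infty$, the diagonal satisfies $x^2=g(\rho)$. So on a short fixed interval of small positive $x$, the weight $f=f_0$ is a parameter for all large $m$. We obtain embedded surfaces $M_m(f)$ for $f$ in a fixed interval $I$.

The first end of $M_m(f)$ has axis $\mathbb R$, weight $f$, and a neck at
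$$c_m(f)=m\big(z_{v_3}(f)+o(1)\big),$$
uniformly on $I$. By Lemma 6(iv), the oscillation on $I$ of the continuous function $(c_{2m}-c_m)/P$ tends to infinity. For large $m$ it therefore takes an integer value. At that $f$, the surfaces $M_m(f)$ and $M_{2m}(f)$ have the same asymptotic unduloids.

A congruence between them would fix the common point $0$ of the axes. But the ratio of their distances from $0$ tends to $2$. ∎

## 6. Embedded triunduloids: proof of Proposition 4

The upper half $M^+$ of an even triunduloid is bounded by three planar curves $\gamma_1,\gamma_2,\gamma_3$. We estimate their normal directions by comparison with unduloids, deduce that they are simple, and conclude that the surface is embedded.

### 6.1 The conjugate cousin as a vector field

In $SO(3)$ form, the cousin equation of [GKS1, Theorem 1.1] gives a map $R:\overline{M^+}\to SO(3)$ with
$$dR(\xi)\,y=2R\big(\langle\xi,y\rangle N-\langle N,y\rangle\xi\big)\qquad(\xi\in TM^+,\ y\in\mathbb R^3).\tag{7}$$
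Put $\Pi=R\mathbf e_3$ and $V=R\mathbf e_1$. The map $\Pi:M^+\to S^2$ is a local diffeomorphism, and it collapses $\gamma_i$ to the point $p_i$ of (B).

The main theorem of [GKS2] says the following. Pulling back the round metric by $\Pi$ gives a bijection from triunduloids, up to rigid motion, to spherical metrics on the oriented open disc whose completion adds exactly three labelled points. These points are called *vertices*.

We regard $V$ as a unit vector field for this metric. Its connection form is
$$\varpi(\xi)=\langle dV(\xi),R\mathbf e_2\rangle=2\langle\xi\times N,\mathbf e_3\rangle .$$
In particular, $V$ is parallel along any curve of vertical mirror symmetry.

Write $N=\sin b\,\nu+\cos b\,\mathbf e_3$, with $\nu$ a horizontal unit vector. By (7), $d\Pi$ sends the tangent vectors $i\nu$ and $-\cos b\,\nu+\sin b\,\mathbf e_3$ to $-2\cos b\,R(i\nu)$ and $2R\nu$. In the orthonormal frame $(R(i\nu),R\nu)$ we get $\varpi=(\tan b,0)$ and $2dx_3=(0,\sin b)$. Since $dx_3$ is closed,
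$$\operatorname{div}\frac{\varpi}{\sqrt{1+|\varpi|^2}}=0.\tag{8}$$
Call a unit field *minimal* if it satisfies (8).

Orient $S^2$ by its inward normal. On $\gamma_i$, (7) gives $d\Pi(\mathbf e_3)=2RN$. So the polar angle $\varphi$ about the vertex $p_i$ extends smoothly to $\gamma_i$, and the radial unit field extends as $RN$. Consequently,
$$\text{on }\gamma_i,\text{ the angle from the radial field to }V\text{ is }\arg N.\tag{9}$$
Let $s$ be arclength on $\gamma_i$ in the direction $iN$. Differentiating $RN$ gives
$$2\,ds=d\varphi+d\arg N.\tag{10}$$
Thus $d\varphi/ds$ is the vertical principal curvature. It is positive, by the Hopf lemma applied to the positive Jacobi field $N_3$. So $\varphi$ parametrizes $\gamma_i$.

### 6.2 The field of an unduloid

Let $p,p'\in S^2$ be at distance $\pi(1-e)$, with $0<e<1$. For $0<\vartheta<\pi$, let $o_\vartheta$ be the point at distance $e\vartheta$ from $p$ in the direction opposite to $p'$. The circles with centre $o_\vartheta$ and radius $\vartheta$ foliate $S^2\setminus\{p,p'\}$, because $e<1$. Their outward unit normal is
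$$V^{p,p'}(X)=\frac{X\cos\vartheta-o_\vartheta}{\sin\vartheta},$$
and $V^{p',p}=-V^{p,p'}$.

This field is minimal, because it is the field of an unduloid. To see this, take the axis $\mathbf e_2$ and the neck $r(\cos\vartheta\,\mathbf e_1+\sin\vartheta\,\mathbf e_3)$, where $2r=1-e$. Let $R$ be the identity at $\vartheta=0$. Along the neck, (7) gives $\Pi=\cos(2r\vartheta)\mathbf e_3+\sin(2r\vartheta)\mathbf e_1$, with $V$ its unit tangent. Along each meridian, (7) shows that $\Pi\cos\vartheta-V\sin\vartheta$ is constant. Its value at the neck is $o_\vartheta$.

**Lemma 9.** *Follow the geodesic that leaves $p$ at angle $\varphi$ from the direction of $p'$. Let $\psi(d)$ be the continuous angle from its tangent to $V^{p,p'}$ at distance $d$. Then $\psi(0+)=-\arcsin(e\sin\varphi)$. If $\sin\varphi=0$, then $\psi=0$ until the geodesic reaches $p'$. Otherwise, put $\psi_0=|\psi(0+)|$. Then:*

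*(a) for $0<d<2\pi$, $\psi$ has the sign of $-\sin\varphi$, and $\psi_0\le|\psi|\le\pi-\psi_0$;*

*(b) if $\cos\varphi\le0$ and $d<\pi$, then $|\psi|\le\arcsin|\sin\varphi|$;*

*(c) if $\cos\varphi=0$ and $d\le\pi/2$, then $|\psi|\le e\pi/2$.*

*Proof.* Take the inner product of $V^{p,p'}$ with the pole of the geodesic. This gives
$$\sin\psi=-\sin\varphi\,\frac{\sin e\vartheta}{\sin\vartheta}.$$
The quotient increases with $\vartheta$, starting from $e$. This proves the first assertions and (a).

The law of cosines gives
$$\cos\vartheta=\cos d\cos e\vartheta-\sin d\sin e\vartheta\cos\varphi .$$
In case (b), it follows that $\cos\vartheta\ge\cos d\cos e\vartheta$. Since $e\vartheta<\vartheta$ and $|\cos d|<1$, this forces $\vartheta+e\vartheta<\pi$. So the quotient is less than $1$, and (b) follows by continuity. In case (c), we then have $e\vartheta<\pi/2$, hence $\cos\vartheta\ge0$. So the quotient is at most $\sin(e\pi/2)$. ∎

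### 6.3 The spherical domain and a maximum principle

Choose points with $\operatorname{dist}(p_1,p_3)=\operatorname{dist}(p_2,p_3)=n$ and $\operatorname{dist}(p_1,p_2)=n'$. Let $e,e'$ be the corresponding eccentricities.

In case (S), let $K$ be the convex triangle with these vertices. In case (F), let $K$ be a hemisphere with the three points on its boundary. Let $2a_i$ be the angle of $K$ at $p_i$, so that $a_i=\pi/2$ in case (F).

Let $T$ be the closure of $S^2\setminus K$, with its vertices removed. A lift of the side $p_ip_j$ cuts the universal cover of $S^2\setminus\{p_i,p_j\}$ into two halves. Attach to $T$, along that side, the half $C_{ij}$ that continues $T$ across it. The result $D$ is a spherical disc with three vertices [GKS2, §2].

Let $M$ now denote the corresponding triunduloid, and identify $M^+$ with $D$. The reflection of $D$ exchanging $p_1$ and $p_2$ corresponds to the vertical mirror symmetry of $M$. Its fixed set $\ell$ is a geodesic ray from the vertex $p_3$ into $C_{12}$. The field $V$ is parallel along $\ell$.

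Let $Z\subset D$ be the discrete set of points lying over $p_1,p_2,p_3$.

**Lemma 10.** *Let $O\subset D\setminus Z$ be open and connected, with nonempty relative boundary. Let $w$ be a bounded continuous angle between two minimal fields on its closure. Then $\sup_Ow\le\sup_{\partial O}w$, and likewise for the infimum.*

*Proof.* Divide the length element of $D$ by the minimum of a small constant and the distance to the vertices. The result is complete. Up to bounded distortion, it consists of three half-planes, three half-strips and a compact piece, so it has quadratic area growth. Points have zero capacity. Hence logarithmic cutoffs give compactly supported functions $\xi_j\to1$ on $D\setminus Z$ with $\int|d\xi_j|^2\to0$. This integral is conformally invariant.

Let $Y$ be the difference of the two fields $\varpi/\sqrt{1+|\varpi|^2}$, ordered so that $dw$ is the corresponding difference of connection forms. Then $\operatorname{div}Y=0$. Also $\langle dw,Y\rangle\ge|Y|^2$, because $\varpi\mapsto\varpi/\sqrt{1+|\varpi|^2}$ is the 1-Lipschitz gradient of a convex function.

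Take $c>\sup_{\partial O}w$ and put $u=(w-c)_+$. Testing against $\xi_j^2u$ gives
$$\int_{u>0}\xi_j^2|Y|^2\le 2\sup u\,\Big(\int_{u>0}\xi_j^2|Y|^2\Big)^{1/2}\|d\xi_j\|_{L^2}.$$
So $Y=0$, and hence $dw=0$, wherever $u>0$. Thus $u$ is constant. It vanishes near $\partial O$, so it is zero. ∎

### 6.4 Comparison with two unduloids

Let $S$ be the great circle bisecting $p_1p_2$ perpendicularly. Let $H$ be the closed hemisphere bounded by $S$ that contains $p_1$. Choose the labels so that the polar angle $\varphi$ at $p_1$ runs across $T$ from $0$ on the side $p_1p_2$ to $2\pi-2a_1$ on the side $p_1p_3$.

The half of $D$ bounded by $\ell$ and containing $p_1$ is
$$D_1=A\cup C_{13},$$
where $A$ is the part $\varphi\le2\pi-2a_1$ of the universal cover of $H\setminus\{p_1\}$.

Let $\ell_1$ be the geodesic $\varphi=\pi-a_1$ from $p_1$ to its first point $p_*$ on $\ell$. Let $\ell_3$ be the arc of $\ell$ from the vertex $p_3$ to $p_*$. In case (F), both have length $\pi/2$. In case (S), both have length less than $\pi$; for $\ell_3$ this holds because $-p_*$ lies inside $K$. Let $B$ be the part of $D_1$ bounded by $\ell_1\cup\ell_3$ that contains $C_{13}$.

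For $j=2,3$, put $V_j=V^{p_1,p_j}$. Let $\psi_j$ be the angle from the radial field at $p_1$ to $V_j$, normalized as in Lemma 9. These angles are single-valued on $H\setminus\{p_1,p_3\}$. They are bounded, since they extend continuously in polar coordinates at the punctures. Put
$$\Delta=\psi_2-\psi_3 .$$

Let $w_2$ on $A$ and $w_3$ on $D_1\setminus Z$ be the angles from $V_2$ and $V_3$ to $V$. Choose them so that $w_3=w_2+\Delta$ on $A$. The circle $S$ is a leaf of the foliation defining $V_2$, so $V_2$ is parallel along $\ell$. After rotating $M$ about the vertical axis, we may assume
$$w_2=0\quad\text{on }\ell .$$

Both $w_j$ are bounded. Indeed, by (A) and (7), on each end $R$ converges with derivatives to a frame of the asymptotic unduloid, with the same two boundary points in $S^2$. For that frame the corresponding angle is constant. By continuity in polar coordinates, $w_j$ extends to the boundary curves and has a limit at infinity in $C_{1j}$. Boundedness of $\Delta$ handles $w_3$ on $A$.

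We need three facts about $\Delta$. Let $\Delta_0$ be its initial value at $p_3$ along $\ell$, and let $\varepsilon$ be its oscillation on $\ell_1\cup\ell_3$.

**First, $\varepsilon\to0$, and $\varepsilon=O(n)$ in case (S).** The geodesic $\ell_1$ makes the angle $\pi-a_1$ with both sides at $p_1$. The geodesic $\ell_3$ makes the angle $\pi-a_3$ with the side $p_3p_1$. Along $\ell$, the function $\Delta$ is a constant minus the angle from the tangent to $V^{p_3,p_1}$. So $\varepsilon$ is at most the sum of three oscillations controlled by Lemma 9.

In case (S), parts (a) and (b) bound each by $a_i-\arcsin(\tilde e\sin a_i)=O(n)$, with $\tilde e\in\{e,e'\}$. In case (F), parts (a)–(c) give
$$\varepsilon\le\pi/2-\arcsin e'+e\pi\longrightarrow0 .$$
At the start of $\ell_1$, we have $\Delta=-\arcsin(e'\sin a_1)-\arcsin(e\sin a_1)$. This stays below a negative constant. So eventually
$$\Delta_0+\varepsilon<0.\tag{11}$$

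**Second, $\Delta\ge0$ on the two sides issuing from $p_1$, within $H$.** By Lemma 9, on $p_1p_3$ we have $\psi_3=0\le\psi_2$. On $p_1p_2$ we have $\psi_2=0\ge\psi_3$.

**Third, on $\ell$ we have $\Delta_0\le\Delta\le\Delta_0+\pi-2\arcsin(e\sin a_3)$.** The ray $\ell$ covers $S$ repeatedly. By Lemma 9(a), the values of $\Delta$ on $S$ lie in an interval of the stated length with $\Delta_0$ as one endpoint. At the midpoint of $p_1p_2$, we have $\Delta\ge0>\Delta_0$. So $\Delta_0$ is the lower endpoint.

Since $w_3=\Delta$ on $\ell$, Lemma 10 gives
$$\Delta_0\le w_3\le\Delta_0+\pi-2\arcsin(e\sin a_3)\quad\text{on }D_1.\tag{12}$$

Put $\mu=\sup_Bw_3$. The boundary of $A$ consists of $\ell$ and the side $p_1p_3$, which lies in $B$. The second fact and Lemma 10 give $w_2\le\max(\mu,0)$ on $A$. Applying Lemma 10 to $B$ then gives
$$\mu\le\max(\mu,0)+\Delta_0+\varepsilon .$$
By (11), this forces $\mu\le\Delta_0+\varepsilon<0$. Finally, $w_2=w_3-\Delta\ge-\varepsilon$ on $\ell_1$, and Lemma 10 extends this bound to $A\setminus B$. We have proved
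$$\Delta_0\le w_3\le\Delta_0+\varepsilon\ \text{ on }B,\qquad -\varepsilon\le w_2\le0\ \text{ on }A\setminus B.\tag{13}$$

### 6.5 The boundary curves are simple

Cut $\gamma_i$ at the point corresponding to the bisector of the angle of $T$ at $p_i$. On each half, let $t\ge0$ be the absolute change of $\varphi$ from the cut point. Let $\Theta(t)$ be the change of $\arg N$, with its sign reversed on the half where $\varphi$ decreases.

By (9), (13), Lemma 9 and the mirror symmetry,
$$\big|\Theta(t)-\arcsin\big(\tilde e\sin(t+a_i)\big)+\arcsin(\tilde e\sin a_i)\big|\le\varepsilon,\tag{14}$$
where $\tilde e$ is the eccentricity of the end that this half enters.

*Case (F).* On both halves of $\gamma_3$, we eventually have $|\Theta|\le2\arcsin e+\varepsilon<\pi/2$. So $\gamma_3$ is a graph over a line.

On $\gamma_1$, we have $\arg N=\psi_3+w_3$, with $|\psi_3|\le\arcsin e$. By (12), $\arg N$ stays in a closed interval of length $\pi$. So some nonzero linear function is weakly monotone along $\gamma_1$. It is strictly monotone, because $\gamma_1$ is analytic and is not a line. Thus $\gamma_1$ and its mirror image $\gamma_2$ are simple.

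*Case (S).* Here $n$ and $n'$ are comparable, and
$$\pi/2-\arcsin\tilde e\ge\sqrt{2(1-\tilde e)}\gg\varepsilon .$$
By (14), each half of $\gamma_i$ is a graph over a line.

It remains to separate the two halves. By (10), the displacement of a half along its initial tangent is
$$y(t)=\tfrac12\int_0^t\cos\Theta\,dt+\tfrac12\sin\Theta(t).$$
The functions $\Theta$ converge uniformly to $\arcsin(\sin(t+a))-a$, where $a=\lim a_i<\pi/3$. For this limit, direct integration shows that $y=\sin t$ on $[0,\pi/2-a]$. Afterwards $y\ge2\cos a-1>0$, and $y(t+2\pi)=y(t)+2\cos a$.

So for a small fixed $t_0>0$, the limit satisfies $y\ge c(1+t)$ on $[t_0,\infty)$, with $c>0$. The actual $y$ differs from the limit by $o(1)(1+t)$. On $(0,t_0]$ it is positive because $|\Theta|<\pi/2$. Hence eventually $y>0$ for all $t>0$. The two halves lie on opposite sides of the normal line at the cut point, so $\gamma_i$ is simple.

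### 6.6 Conclusion

Each $\gamma_i$ is a simple proper curve. Let $U_i$ be the component of $\mathbb C\setminus\gamma_i$ into which $N$ points. By (A), vertical projection is proper on $\overline{M^+}$ and is a local diffeomorphism on $M^+$. Let $\mathfrak m(z)$ be the number of preimages of $z\in\mathbb C$.

Crossing $\gamma_i$ into $U_i$ lowers $\mathfrak m$ by one. Hence $\mathfrak m+\sum\mathbf 1_{U_i}$ is constant off the three curves.

Evaluate this constant at a distant point on the axis of the end between $\gamma_1$ and $\gamma_2$. There $\mathfrak m=1$, because the ends have distinct directions. The point lies in neither $U_1$ nor $U_2$. The simple symmetric curve $\gamma_3$ meets the mirror line only once, and the projection of $\ell$ leaves that intersection on the inner side. So the point is not in $U_3$ either. Therefore
$$\mathfrak m+\mathbf 1_{U_1}+\mathbf 1_{U_2}+\mathbf 1_{U_3}=1 .$$

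Since the projection of $M^+$ is open, it is injective, and its image avoids the closures of the $U_i$. Suppose two boundary curves met. They would be tangent with opposite outward normals, because the $U_i$ are disjoint. The inner side of one, which is covered by $M^+$, would then meet the outer side of the other. This contradicts the identity.

So $\overline{M^+}$ projects injectively, and $M$ is embedded. This proves Proposition 4 and completes the proofs of Theorems 1 and 2. ∎
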